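\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Representation growth in arbitrary characteristic]{Representation growth of compact special linear groups in arbitrary characteristic}
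\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO$ be any compact discrete valuation ring. We prove that the abscissa of convergence of the representation zeta function of $\SL_n(\cO)$, $n\geq3$, is at most $1/2+6/(n-2)$, with no assumption on the characteristic or the residue field.

We also compare this abscissa with that of the twist zeta function of $\GL_n(\cO)$. H\"as\"a and Stasinski showed that the two agree unless the characteristic of $\cO$ divides $n$. We show that they always differ by $O(1/n^2)$, and that for $n=3$ both equal $2/3$ for every $\cO$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a profinite group $G$ has a finite number $r_i(G)$ of continuous irreducible complex representations of each dimension $i$. The degree of polynomial growth of $r_1(G)+\dots+r_N(G)$ is the abscissa of convergence $\alpha(G)$ of the representation zeta function
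\[
\zeta_G(s)=\sum_{i\geq1}r_i(G)i^{-s}.
\]
This paper concerns $G=\SL_n(\cO)$, where $\cO$ is a compact discrete valuation ring of residue characteristic $p$. Larsen and Lubotzky \cite{LL} proved that $\alpha(\SL_n(\cO))$ is at least $2/n$ and at least $1/15$. In particular, it does not tend to $0$ as $n$ grows.

For $n=2$ the abscissa is $1$. This is due to Jaikin-Zapirain \cite{Jaikin} for odd $p$, and to Avni, Klopsch, Onn and Voll \cite{AKOV1} in characteristic $0$. In characteristic $2$, H\"as\"a and Stasinski \cite{HS} placed it in the interval $[1,5/2]$, and Hassain and Singla \cite{MS} found the exact value. For $n=3$ the abscissa is $2/3$ away from small residue characteristics, by \cite{AKOV2} in characteristic $0$ and by Onn, Prasad and Singla \cite{OPS} in positive characteristic. For general $n$ and $\cO$ of characteristic $0$, Aizenbud and Avni \cite{AA} obtained the upper bound $22$, which Budur \cite{Budur} lowered to $2$. These two bounds rest on rational singularities, and reach positive characteristic by transfer only when $p$ is large in terms of $n$.

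\subsection*{Zeta functions of $\SL_n(\cO)$}
Our main result, Theorem~\ref{thm:main}, is that
\[
\alpha(\SL_n(\cO))\leq\frac12+\frac{6}{n-2}
\]
for every $n\geq3$ and every $\cO$. This includes the rings $\F_q[[t]]$ whose characteristic divides $n$.

\subsection*{Twist zeta functions of $\GL_n(\cO)$}
The twist zeta function of $\GL_n(\cO)$, introduced in \cite{HS}, counts irreducible representations up to tensoring with linear characters. Write $\tilde\alpha(\GL_n(\cO))$ for its abscissa. H\"as\"a and Stasinski proved that $\tilde\alpha(\GL_n(\cO))=\alpha(\SL_n(\cO))$ if the characteristic of $\cO$ does not divide $n$, and left the remaining case open. Theorem~\ref{thm:compare} extends their result to an inequality valid for all $\cO$. Together with Theorem~\ref{thm:main} it gives
\[
0\leq\alpha(\SL_n(\cO))-\tilde\alpha(\GL_n(\cO))=O(1/n^2),
\]
with an absolute constant. In Theorem~\ref{thm:SL3} we settle the first open case, by showing that
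\[
\alpha(\SL_3(\cO))=\tilde\alpha(\GL_3(\cO))=2/3\qquad\text{for every }\cO.
\]

The Kirillov orbit method is not available in this generality. We use instead the Fourier transform on the matrix algebra, which attaches to each irreducible character a two-sided orbit of matrices. This is the supercharacter theory of Diaconis and Isaacs \cite{DI}. The number of characters attached to a two-sided orbit equals the number of similarity classes in it (see also Marberg \cite{Marberg}). In Section~\ref{sec:twist} we bound the degrees of these characters from below, by an argument suggested by the notions of rank of Gurevich and Howe \cite{GH}. In Section~\ref{sec:count} we bound the number of similarity classes from above and deduce the main theorem. Section~\ref{sec:SL3} treats $n=3$, and Section~\ref{sec:proof} proves a lemma from linear algebra.

\begin{rem*}
We do not claim that the constant $1/2$ is optimal. Nor do we decide whether the two abscissae coincide when $n\geq4$ is divisible by the characteristic.
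\end{rem*}

\subsection*{Notation}
Let $F$ be the fraction field of $\cO$, let $\mfp=\varpi\cO$ be the maximal ideal and $\F_q$ the residue field. The absolute value on $\overline F$ satisfies $|\varpi|=q^{-1}$, and $\log$ means $\log_q$. We fix $n\geq2$ and put
\[
\Lambda=\M_n(\cO),\qquad G=\GL_n(\cO),\qquad d=\lfloor n/2\rfloor,\qquad D=d(n-d)=\lfloor n^2/4\rfloor.
\]
If $\cO$ has characteristic $p$ and $p^a$ is the largest power of $p$ dividing $n$, let $\epsilon=1-p^{-a}$. In characteristic $0$, let $\epsilon=0$. The constants implied by $\ll$ and $\asymp$ depend only on $n$, $\cO$ and, where it occurs, $s$.

The \emph{type} of a matrix $x$ over a finite extension of $F$ is the sequence $\nu_1(x)\geq\nu_2(x)\geq\dots\geq0$ such that $q^{\nu_1+\dots+\nu_i}$ is the largest absolute value of a minor of size at most $i$, the empty minor being $1$. It depends only on $x$ modulo integral matrices. We put $h(x)=\sum_i\nu_i(x)$. For an $a\times b$ matrix over $F$ we have $q^{h(x)}=[\cO^a+x\cO^b:\cO^a]$. The $a\times b$ matrices over $F/\cO$ of type $\nu$ form one orbit under $\GL_a(\cO)\times\GL_b(\cO)$, whose size is
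\begin{equation}\label{eq:cartan}
\asymp q^{\sum_i(a+b+1-2i)\nu_i}.
\end{equation}
For real $t\geq0$, let $\rk_t(x)=\#\{i\mid\nu_i(x)>t\}$. This is the least rank of a matrix $x'$ such that all entries of $x-x'$ have absolute value at most $q^t$. Hence
\begin{equation}\label{eq:subadd}
\rk_t(x+y)\leq\rk_t(x)+\rk_t(y).
\end{equation}
Finally, for a type $\nu=(\nu_1,\dots,\nu_n)$ we set
\[
|\nu|=\sum_{i=1}^n\nu_i,\qquad\Delta(\nu)=\sum_{i=1}^d(n+1-2i)\nu_i.
\]

\section{Twist classes and their dimensions}\label{sec:twist}

By compactness, there is an integer $\ell\geq1$ with the following property: every polynomial over $\cO$ in the matrix entries, of degree at most $n^2$ and non-zero modulo $\mfp$, takes a value outside $\mfp^\ell$ somewhere on $G$. We fix such an $\ell$ and work with the group
\[
H=1+\mfp^\ell\Lambda.
\]
For $\theta\in\Irr(H)$ and a character $\chi$ of $1+\mfp^\ell$, we write $\theta\chi$ for $\theta\cdot(\chi\circ\det)$. These characters form the \emph{twist class} $[\theta]$. Let $\Gamma(\theta)=\{\chi\mid\theta\chi=\theta\}$. The \emph{level} of $\chi$ is the least $r\geq0$ such that $\chi$ is trivial on $1+\mfp^{\ell+r}$.

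\begin{lem}\label{lem:reduction}
The abscissa of $\sum_{[\theta]}\theta(1)^{-s}$ is $\tilde\alpha(\GL_n(\cO))$, and it is at most $\alpha(\SL_n(\cO))$. Moreover, $\alpha(\SL_n(\cO))\leq s$ for every $s>0$ such that
\begin{equation}\label{eq:SLsum}
\sum_{[\theta]}|\Gamma(\theta)|^{1+s}\,\theta(1)^{-s}<\infty.
\end{equation}
\end{lem}

\begin{proof}
Since $\SL_n(\cO)$ has finite abelianisation, we may compute $\tilde\alpha$ using only twists by characters of the determinant. Every character of $1+\mfp^\ell$ extends to $\cO^\times$. So each twist class of $G$ lies over at least one and at most $[G:H]$ twist classes of $H$, and vice versa, and the corresponding dimensions differ by a factor of at most $[G:H]$. This proves the first claim.

Let $S=H\cap\SL_n(\cO)$. It has finite index in $\SL_n(\cO)$, and therefore the same abscissa \cite[Corollary~4.5]{LL}. As $H/S\cong1+\mfp^\ell$ is abelian, each irreducible character of $S$ lies under exactly one twist class, and $\langle\theta|_S,\theta|_S\rangle=|\Gamma(\theta)|$. Thus $\theta|_S$ is a sum of at most $|\Gamma(\theta)|$ irreducible characters, all of the same degree. It follows that $\zeta_S(s)$ lies between $\sum_{[\theta]}\theta(1)^{-s}$ and the sum in \eqref{eq:SLsum}.
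\end{proof}

\subsection{The support of a character}
Fix an additive character $\psi$ of $F$ which is trivial on $\mfp^\ell$ but not on $\mfp^{\ell-1}$. The functions
\[
\psi_x(1+a)=\psi(\tr(xa)),\qquad x\in\M_n(F)/\Lambda,
\]
form an orthonormal basis of the locally constant functions on $H$, for the Haar probability measure. For $g_1,g_2\in H$, the function $g\mapsto\psi_x(g_1gg_2)$ is a multiple of $\psi_{g_2xg_1}$. Hence the $\psi_x$ with $x$ in one two-sided $H$-orbit span a finite-dimensional space which is stable under left and right translation. Such a space is a sum of full spaces of matrix coefficients of irreducible representations.

Consequently, each $\theta\in\Irr(H)$ is a linear combination of the $\psi_x$ with $x$ in a single two-sided orbit. We call this orbit the \emph{support} $\Sigma(\theta)$. Its elements have a common type $\nu(\theta)$.

\begin{lem}\label{lem:kernel}
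Let $\cX$ be a finite union of two-sided $H$-orbits. For every $g\in H$,
\[
\sum_{\Sigma(\theta)\subseteq\cX}|\theta(g)|^2=\#\{x\in\cX\mid gx=xg\}.
\]
In particular, the number of $\theta$ with $\Sigma(\theta)\subseteq\cX$ is the number of $H$-conjugacy classes in $\cX$.
\end{lem}

\begin{proof}
The class functions in the span of $\{\psi_x\mid x\in\cX\}$ have two orthonormal bases. One consists of the characters $\theta$ in the sum. The other consists of the functions $|\Omega|^{-1/2}\sum_{x\in\Omega}\psi_x$, for the $H$-conjugacy classes $\Omega\subseteq\cX$. The sum of the squared absolute values at $g$ is the same for both bases. The left hand side therefore equals
\[
\int_H\sum_{x\in\cX}\psi_x(ugu^{-1})\overline{\psi_x(g)}\,du
=\int_H\sum_{x\in\cX}\psi\bigl(\tr(u^{-1}x(ug-gu))\bigr)\,du.
\]
Replace $x$ by $ux$ in the inner sum and write $u=1+a$. The summand becomes $\psi(\tr((gx-xg)a))$. Its integral over $a\in\mfp^\ell\Lambda$ is $1$ if $gx-xg\in\Lambda$, and $0$ otherwise. The last assertion follows by integrating over $g$.
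\end{proof}

\subsection{The effect of twisting}
Let $r\geq1$. If $\chi$ has level at most $r$, there is a $c_\chi\in\mfp^{-r}$ such that $\chi(1+u)=\psi(c_\chi u)$ for $u\in\mfp^{\ell+r-1}$. Every element of $\mfp^{-r}$ arises in this way, and $\chi$ has level exactly $r$ if and only if $|c_\chi|=q^r$.

\begin{lem}\label{lem:twist}
Given $\theta$ and $r\geq1$, there is an $x\in\Sigma(\theta)$ such that $\Sigma(\theta\chi)$ meets $x+c_\chi+\mfp^{1-r}\Lambda$ for every $\chi$ of level at most $r$.
\end{lem}

\begin{proof}
Restrict all functions to $1+\mfp^{\ell+r-1}\Lambda$. There $\chi\circ\det=\psi_{c_\chi}$, and the $\psi_x$, with $x$ taken modulo $\mfp^{1-r}\Lambda$, form a basis. The restriction of $\theta$ is non-zero, so it involves some $\psi_x$ with $x\in\Sigma(\theta)$. Then the restriction of $\theta\chi$ involves $\psi_{x+c_\chi}$.
\end{proof}

\begin{defn}
A matrix $x\in\M_n(F)$ is \emph{$m$-reduced} if $r=\nu_m(x)$ is positive and $\nu_m(x-c)\geq r$ for all $c\in\mfp^{-r}$.
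\end{defn}

If $\nu_m(x)>\nu_{n+1-m}(x)$, then $x$ is automatically $m$-reduced. Indeed, only $|c|=q^r$ needs checking, and in that case \eqref{eq:subadd} gives $\rk_{r-1}(x-c)\geq n-\rk_{r-1}(x)\geq m$.

\begin{cor}\label{cor:twist}
Let $\theta\in\Irr(H)$ have type $\nu$.
\begin{enumerate}
\item If $\nu_m$ is positive and minimal in the twist class of $\theta$, then $\Sigma(\theta)$ contains an $m$-reduced element.
\item Every $\chi\in\Gamma(\theta)$ has level at most $\nu_{\lceil n/2\rceil}$. The number of $\chi\in\Gamma(\theta)$ of level at most $r$ is $\ll q^{\epsilon r}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take the element given by Lemma~\ref{lem:twist} with $r=\nu_m$. For (2), let $\chi\in\Gamma(\theta)$ have level $r\geq1$. By the lemma, two elements $x,x'$ of $\Sigma(\theta)$ differ by $c_\chi$ modulo $\mfp^{1-r}\Lambda$. So $n\leq2\rk_{r-1}(x)$ by \eqref{eq:subadd}, which is the first claim.

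Comparing central characters gives $\chi^n=1$. If $\epsilon=0$, there are only finitely many such $\chi$. Otherwise, the number of those of level at most $r$ is the number of $u\in\mfp^\ell/\mfp^{\ell+r}$ with $u^{p^a}\in\mfp^{\ell+r}$, which is $\ll q^{\epsilon r}$.
\end{proof}

\subsection{A lower bound for the dimension}
The proof of the next lemma is postponed to Section~\ref{sec:proof}.

\begin{lem}\label{lem:corner}
Let $1\leq m\leq n/2$ and let $x\in\M_n(F)$ be $m$-reduced of type $\nu$. For some $g\in G$, the lower left $m\times m$ minor of $g^{-1}xg$ has absolute value greater than $q^{\nu_1+\dots+\nu_m-\ell}$.
\end{lem}

\begin{prop}\label{prop:dim}
Let $\theta$ have type $\nu$, and suppose that $\Sigma(\theta)$ contains an $m$-reduced element, where $m\leq n/2$. Then
\[
\theta(1)\gg q^{\sum_{i\leq m}(n+1-2i)\nu_i}.
\]
In particular, every twist class contains a $\theta$ with $\theta(1)\gg q^{\Delta(\nu(\theta))}$.
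\end{prop}

\begin{proof}
Conjugating $\theta$ by an element of $G$, we may assume that a representative $x$ of an element of $\Sigma(\theta)$ satisfies Lemma~\ref{lem:corner} with $g=1$. Multiplying $x$ on either side by elements of $H$ changes its $m\times m$ minors by at most $q^{\nu_1+\dots+\nu_m-\ell}$. So the conclusion of the lemma holds for every $x'\in HxH$. Let $\sigma$ be the type of the lower left $(n-m)\times m$ block of such an $x'$. Then $\sigma_i\leq\nu_i$ and $\sum_{i\leq m}\sigma_i>\sum_{i\leq m}\nu_i-\ell$, whence $\sigma_i>\nu_i-\ell$ for all $i\leq m$.

Let $U\leq H$ be the abelian group of matrices $\left[\begin{smallmatrix}1_m&*\\0&1_{n-m}\end{smallmatrix}\right]$. Each $\psi_{x'}|_U$ is a character of $U$, parametrised by the block just considered, and $\theta|_U$ is a linear combination of these. So one of them occurs in $\theta$, together with all its conjugates under the block diagonal subgroup of $H$. The first assertion now follows from \eqref{eq:cartan}.

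For the second, choose $\theta$ in its class with $\nu_d$ minimal. If $\nu_d>0$, use Corollary~\ref{cor:twist}(1) and $m=d$. If $\nu_d=0$ and $\nu\neq0$, let $m$ be the number of positive $\nu_i$. Then every element of $\Sigma(\theta)$ is $m$-reduced. The case $\nu=0$ is trivial.
\end{proof}

\begin{thm}\label{thm:compare}
For every $\cO$ and every $n\geq2$, the number $\tilde\alpha=\tilde\alpha(\GL_n(\cO))$ satisfies
\[
\tilde\alpha\leq\alpha(\SL_n(\cO))\leq\tilde\alpha+\frac{\epsilon(1+\tilde\alpha)}{D-\epsilon}.
\]
\end{thm}

\begin{proof}
Represent each twist class as in Proposition~\ref{prop:dim}. Since $\Delta(\nu)\geq D\nu_d$, Corollary~\ref{cor:twist}(2) gives $|\Gamma(\theta)|\ll q^{\epsilon\nu_d}\ll\theta(1)^{\epsilon/D}$. Hence \eqref{eq:SLsum} holds as soon as $s-(1+s)\epsilon/D>\tilde\alpha$, and Lemma~\ref{lem:reduction} applies.
\end{proof}

\section{Counting similarity classes}\label{sec:count}

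Fix a type $\nu$, and let $\cX_\nu\subset\M_n(F)/\Lambda$ be the set of matrices of this type. We will bound the number $N(\nu)$ of $G$-conjugacy classes in $\cX_\nu$.

For $x\in\M_n(F)$, let $A_x=\{a\in\Lambda\mid xa-ax\in\Lambda\}$ and
\[
W(x)=[\Lambda:A_x]=[\Lambda+[x,\Lambda]:\Lambda].
\]
The set $A_x$ is an order, and the stabiliser of $x+\Lambda$ in $G$ lies between $1+\varpi A_x$ and $A_x$. So the class of $x+\Lambda$ has $\asymp W(x)$ elements, and
\begin{equation}\label{eq:N}
N(\nu)\asymp\sum_{x\in\cX_\nu}W(x)^{-1}.
\end{equation}

\subsection{Reduction to Hessenberg matrices}
A matrix $x$ is \emph{Hessenberg} if $x_{ij}=0$ for $i>j+1$. In that case we put $P(x)=\prod_{i<n}|x_{i+1,i}|^{n-i}$.

\begin{lem}\label{lem:PW}
If $x\in\M_n(F)$ is Hessenberg, then $W(x)\geq P(x)^2$.
\end{lem}

\begin{proof}
The pairing $(a,b)\mapsto\tr(x[a,b])$ on $\Lambda/A_x$, with values in $F/\cO$, is non-degenerate. It vanishes on the image of the lattice $\mathfrak n\subset\Lambda$ of strictly upper triangular matrices. Hence $W(x)^{1/2}$ is at least the order of this image, which is $[\Lambda+[x,\mathfrak n]:\Lambda]$. This index is at least the absolute value of any minor of the map $\mathfrak n\to\M_n(F)$, $a\mapsto[x,a]$.

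Let $E_{kl}$ be the matrix units. For $i<j$ and $k<l$, the $(i+1,j)$ entry of $[x,E_{kl}]$ vanishes unless $k>i$ or $(k,l)=(i,j)$. In the second case it equals $x_{i+1,i}$. The corresponding minor is therefore triangular, of absolute value $P(x)$.
\end{proof}

Let $\cH_\nu\subseteq\cX_\nu$ consist of the classes of the Hessenberg matrices whose subdiagonal entries have the form $\varpi^{-b_i}$, with integers $b_i\geq0$. We evaluate $P$ on such representatives.

\begin{lem}\label{lem:hess}
We have $N(\nu)\ll\sum_{x\in\cH_\nu}W(x)^{-1/2}$.
\end{lem}

\begin{proof}
We normalise the columns in the sum \eqref{eq:N} one at a time. Suppose that the first $i-1$ columns have the required shape. Conjugation by $\GL_{n-i}(\cO)$, acting on the last $n-i$ coordinates, preserves these columns and $W$. The part of column $i$ below the diagonal lies in the orbit of a unique vector $(\varpi^{-b_i},0,\dots,0)$, and this orbit has at most $q^{(n-i)b_i}$ elements. So we may restrict the sum to these vectors if we insert the weight $q^{(n-i)b_i}$. In the end we get $N(\nu)\ll\sum_{x\in\cH_\nu}P(x)W(x)^{-1}$, and we apply Lemma~\ref{lem:PW}.
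\end{proof}

\begin{lem}\label{lem:columns}
Let $c\in\overline F$ have degree at most $n$ over $F$, with $|c|\leq q^{\nu_1}$. The number of $x\in\cH_\nu$ such that $x-c$ has a given type $\sigma$ is
\[
\ll(1+\nu_1)^{n^2+n}\,q^{\sum_i(n+1-i)\sigma_i}.
\]
\end{lem}

\begin{proof}
Let $E=F(c)$. Let $y_j$ be the matrix formed by the first $j$ columns of $x-c$, and put $S_l^j=\nu_1(y_j)+\dots+\nu_l(y_j)$, with $S_0^j=0$. There are $\ll(1+\nu_1)^{n^2+n}$ possibilities for these numbers and the subdiagonal of $x$. Fix them, and suppose that $y_{j-1}$ has been chosen.

The matrix $y_{j-1}$ is supported in the first $j$ rows. Bring it to Smith normal form by column operations and by row operations from $\GL_j(\cO_E)$. Let $z_1,\dots,z_j$ be the first $j$ entries of column $j$ of $x-c$, after the same row operations. For $l\leq j$, consider the minor of $y_j$ formed by $z_l$ and those of the first $l-1$ diagonal entries which are not integral. It shows that
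\[
\log|z_l|\leq S_l^j-S_{l-1}^{j-1}.
\]
These inequalities define an $\cO_E$-lattice $\mathcal L\supseteq\cO_E^j$ with determinant of absolute value $q^{T_j-T_{j-1}}$, where $T_j=\sum_{l\leq j}S_l^j$. Two choices for column $j$ of $x$ differ by an element of $\mathcal L\cap F^j$. The $\cO_E$-span of this lattice lies in $\mathcal L$, so $[\mathcal L\cap F^j:\cO^j]\leq q^{T_j-T_{j-1}}$. The product over $j$ is at most $q^{T_n}$, and $T_n=\sum_i(n+1-i)\sigma_i$.
\end{proof}

\subsection{A small set of scalars}
We next bound $W(x)$ from below in terms of the type of $x-c$, for a suitable scalar $c$. An eigenvalue of $x$ would do, but wild ramification makes the possible eigenvalues hard to count. We avoid this by first moving $x$ to a better lattice.

\begin{lem}\label{lem:centres}
There is a set $\cC\subset\overline F$ of size $\ll(1+\nu_1)^nq^{|\nu|}$, whose elements have degree at most $n$ and absolute value at most $q^{\nu_1}$, with the following property. For each $x\in\cX_\nu$ there is a $c\in\cC$ such that
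\[
h(x-c)\leq|\nu|\qquad\text{and}\qquad W(x)\gg q^{nh(x-c)}.
\]
\end{lem}

\begin{proof}
Choose a representative $x\in\M_n(F)$ with separable characteristic polynomial. Then $F[x]$ is a product of fields $E_i$, with maximal order $\mathcal R=\prod\cO_{E_i}$. Let $\delta(a)=xa-ax$. For a lattice $L\subset F^n$, put
\[
M_L=\Hom(L,\cO^n)\subset\M_n(F),\qquad\omega(L)=\log[M_L+\delta M_L:M_L].
\]
Thus $W(x)=q^{\omega(\cO^n)}$. We have $M_{L+L'}=M_L\cap M_{L'}$ and $M_{L\cap L'}=M_L+M_{L'}$. The operation $M\mapsto M+\delta M$ preserves sums and inclusions. Comparing volumes, we get
\[
\omega(L+L')+\omega(L\cap L')\leq\omega(L)+\omega(L').
\]
So the lattices which minimise $\omega$ are closed under sums. They are also permuted by $\mathcal R^\times$, because right multiplication by $\mathcal R^\times$ commutes with $\delta$. Summing over one orbit, which is finite, gives a minimiser $L$ that is stable under $\mathcal R^\times$, and hence under $\varpi\mathcal R$. The lattice $L'=\mathcal RL$ satisfies $\varpi L'\subseteq L\subseteq L'$, so
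\[
\omega(L')\leq\omega(L)+n^2\leq\log W(x)+n^2.
\]
Let $y$ be the matrix of $x$ in a basis of $L'\cong\mathcal R$. Then $\omega(L')$ is the value of $h$ on the operator $a\mapsto xa-ay$, written in the standard basis of $\Lambda$. This value depends only on the $G$-conjugacy class of $y+\Lambda$.

We count the classes $y+\Lambda$ which arise as $x$ varies. We may take $y$ to be block diagonal, with blocks $y_i\in\mfp^{-m_i}\M_{e_i}(\cO)$. Here $e_i=[E_i:F]$, and $m_i\geq0$ is the least integer such that the image of $x$ in $E_i$ has absolute value at most $q^{m_i}$. The coefficients of the characteristic polynomial of $x$ have absolute value at most $q^{|\nu|}$. Therefore $\sum e_im_i\leq|\nu|+n$, and also $m_i\leq\nu_1$. The ring $\cO_{E_i}$ is generated over $\cO$ by a unit, so $y_i$ commutes with an invertible matrix which is cyclic modulo $\mfp$.

Fix $e,m\geq1$, and consider the $z\in\mfp^{-m}\M_e(\cO)/\M_e(\cO)$ whose centraliser in $\GL_e(\cO/\mfp^m)$ contains an element that is cyclic modulo $\mfp$. Such elements then make up a proportion at least $q^{-e^2}$ of the centraliser. On the other hand, a cyclic element commutes with exactly $q^{em}$ matrices $z$. By counting commuting pairs, these $z$ fall into at most $q^{e^2+em}$ conjugacy classes. It follows that $\ll(1+\nu_1)^nq^{|\nu|}$ classes $y+\Lambda$ arise.

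Choose one matrix in each of these classes. Let $\cC$ consist of $0$ and the eigenvalues of the chosen matrices. Given $x$, we may take $y$ to be one of the chosen matrices, with eigenvalues $c_1,\dots,c_n$. Over the integers of a splitting field, $y$ is conjugate to a triangular matrix. The operator $a\mapsto xa-ay$ then becomes block triangular, with diagonal blocks $x-c_i$. A product of minors of the diagonal blocks is a minor of the operator, so
\[
\omega(L')\geq\sum_{i=1}^nh(x-c_i).
\]
It remains to take the $c\in\cC$ which minimises $h(x-c)$.
\end{proof}

\begin{prop}\label{prop:count}
There is a constant $C$, depending only on $n$, such that
\[
N(\nu)\ll(1+\nu_1)^C\,q^{(\Delta(\nu)+3|\nu|)/2}.
\]
\end{prop}

\begin{proof}
Split the sum in Lemma~\ref{lem:hess} according to the scalar $c$ from Lemma~\ref{lem:centres} and the type $\sigma$ of $x-c$. There are $\ll(1+\nu_1)^{2n}q^{|\nu|}$ parts. By Lemma~\ref{lem:columns}, each part is bounded, up to a power of $1+\nu_1$ and a constant, by $q$ raised to the power
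\[
\sum_{i=1}^n(n+1-i)\sigma_i-\frac n2|\sigma|=\frac12\sum_{i=1}^n(n+1-2i)\sigma_i+\frac12|\sigma|.
\]
Since $|\sigma|\leq|\nu|$, it suffices to show that $\sum_{i=1}^n(n+1-2i)\sigma_i\leq\Delta(\nu)$. Put $f(k)=k(n-k)=\sum_{i\leq k}(n+1-2i)$. Then
\begin{equation}\label{eq:integrals}
\begin{split}
\sum_{i=1}^n(n+1-2i)\sigma_i&=\int_0^\infty f(\rk_t(x-c))\,dt,\\
\Delta(\nu)&=\int_0^\infty f(\min\{\rk_t(x),d\})\,dt.
\end{split}
\end{equation}
We compare the integrands. If $\rk_t(x)\geq d$, the second is $D$, the maximum of $f$ on the integers. Suppose that $\rk_t(x)<d$. If $|c|\leq q^t$, then $\rk_t(x-c)=\rk_t(x)$. If $|c|>q^t$, then $\rk_t(x-c)\geq n-\rk_t(x)$ by \eqref{eq:subadd}. In both cases $f(\rk_t(x-c))\leq f(\rk_t(x))$.
\end{proof}

\subsection{Estimating the zeta functions}

\begin{thm}\label{thm:main}
For every compact discrete valuation ring $\cO$ and every $n\geq3$,
\[
\tilde\alpha(\GL_n(\cO))\leq\frac12+\frac{3n}{2D}
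\qquad\text{and}\qquad
\alpha(\SL_n(\cO))\leq\frac12+\frac{3(n+\epsilon)}{2(D-\epsilon)}\leq\frac12+\frac6{n-2}.
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:kernel}, at most $[G:H]N(\nu)$ irreducible characters of $H$ have type $\nu$. Propositions~\ref{prop:dim} and~\ref{prop:count} give, for $s>0$,
\[
\sum_{[\theta]}\theta(1)^{-s}\ll\sum_\nu(1+\nu_1)^C\,q^{(1/2-s)\Delta(\nu)+3|\nu|/2}.
\]
For $0\leq k\leq n$ we have $k\leq(n/D)f(\min\{k,d\})$, so $|\nu|\leq(n/D)\Delta(\nu)$ by \eqref{eq:integrals}. Also $\Delta(\nu)\geq\nu_1$. Hence the series converges for $s>1/2+3n/(2D)$, and Lemma~\ref{lem:reduction} gives the first bound. The second follows from Theorem~\ref{thm:compare}. For the last inequality, use $\epsilon<1$, $D\geq(n^2-1)/4$ and $(n+1)(n-2)\leq n^2-5$.
\end{proof}

\section{The abscissa of $\SL_3(\cO)$}\label{sec:SL3}

In this section $n=3$. For integers $R\geq T\geq1$, let $\cY=\cY(R,T)\subset\M_3(F)/\Lambda$ be the set of $2$-reduced matrices with $\nu_1=R$ and $\nu_2=T$. It is stable under $G$-conjugation and transposition, and under addition of scalars from $\mfp^{-T}$ and of matrices from $\mfp^{1-T}\Lambda$. By \eqref{eq:cartan}, $|\cY|\ll q^{5R+4T}$.

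To a matrix $x\in\M_3(F)$ with $\nu_1=R$ and $\nu_2=T$ we attach the integral matrices
\[
\beta=\varpi^Rx,\qquad\gamma=\varpi^{R+T}\adj(x).
\]
For $c\in\cO$ we have
\begin{equation}\label{eq:adj}
\varpi^{R+T}\adj(x-\varpi^{-T}c)=\gamma-c(\tr\beta-\beta)+\varpi^{R-T}c^2,
\end{equation}
and $x$ is $2$-reduced precisely when this is non-zero modulo $\mfp$ for all $c$. Multiplying $x$ on either side by an element of $H$ does not change $\beta$ or $\gamma$ modulo $\mfp^\ell$. Thus $\cY$ is a union of two-sided $H$-orbits. For $v\in\cO^3$, put
\[
\Phi_x(v)=\det(v,\beta v,\gamma v)=\varpi^{2R+T}\det(v,xv,x^2v).
\]

\begin{lem}\label{lem:cyclic}
Let $x$ represent an element of $\cY$. For at least one of $x$ and its transpose, the polynomial $\Phi$ is non-zero modulo $\mfp$. In particular, $1,\beta,\gamma$ are linearly independent modulo $\mfp$.
\end{lem}

\begin{proof}
We work modulo $\mfp$. If $R=T$, then $\beta-c$ has rank at least $2$ for all $c\in\F_q$. So $\beta$ is cyclic and $\Phi_x\neq0$.

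If $R>T$, then $\beta=a\otimes b$ has rank one, and $\beta\gamma=0$. The polynomial $\Phi_x(v)=b(v)\det(v,a,\gamma v)$ vanishes only if $\gamma$ is a scalar plus a matrix $a\otimes b'$. Likewise, the polynomial for the transpose vanishes only if $\gamma$ is a scalar plus a matrix $a'\otimes b$. If both vanish, then $\gamma=\lambda+\mu\beta$ with $\lambda,\mu\in\F_q$. Now $\beta\gamma=0$ forces $\gamma=-\mu(\tr\beta-\beta)$, so \eqref{eq:adj} vanishes for $c=-\mu$, a contradiction.
\end{proof}

\begin{lem}\label{lem:dim3}
If $x\in\cY$, then $W(x)\gg q^{4R+2T}$. If $\Sigma(\theta)\subseteq\cY$, then $\theta(1)\gg q^{2R+T}$.
\end{lem}

\begin{proof}
Both statements are unaffected by $G$-conjugation and by transposition. By Lemma~\ref{lem:cyclic} and the choice of $\ell$, we may assume that $\Phi_x(e_1)\notin\mfp^\ell$, where $e_1$ is the first basis vector. In the second statement, $x$ represents an element of $\Sigma(\theta)$. Conjugation by $\diag(1,\GL_2(\cO))$ preserves this assumption. If $x$ is Hessenberg, then $P(x)=q^{2R+T}|\Phi_x(e_1)|$. So the first statement follows from Lemma~\ref{lem:PW}.

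The elements of $\cY$ are $1$-reduced, so for $T<\ell$ the second statement follows from Proposition~\ref{prop:dim}. Let $T\geq\ell$. Then $\Phi_{x'}(e_1)\notin\mfp^\ell$ for every representative $x'$ of every element of $\Sigma(\theta)$. Put $U_{ij}=1+\mfp^\ell E_{ij}$. After conjugating by $\diag(1,\GL_2(\cO))$, we may assume that $\theta$ contains a character $\lambda$ of $U_{12}U_{13}$ which is trivial on $U_{13}$. The $\lambda$-eigenspace is stable under $U_{23}$. Hence $\theta$ contains a character $u\mapsto\psi(b_1u_{12}+b_2u_{23})$ of the upper unitriangular subgroup of $H$. By orthogonality, $\Sigma(\theta)$ contains the class of a Hessenberg matrix with subdiagonal $b_1,b_2$. It follows that $|b_1^2b_2|>q^{2R+T-\ell}$.

The character $\lambda$ has $\gg|b_1|^2$ conjugates under $H\cap\diag(1,\GL_2(\cO))$. Its eigenspace is stable under $\diag(1,1,1+\mfp^\ell)$, and so contains $\gg|b_2|$ characters of $U_{23}$. Therefore $\theta(1)\gg|b_1^2b_2|$.
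\end{proof}

\begin{lem}\label{lem:fixed}
Let $\chi$ have level $r\geq0$. The number of $\theta$ with $\Sigma(\theta)\subseteq\cY$ and $\theta\chi=\theta$ is $\ll q^{R+2T-2r}$.
\end{lem}

\begin{proof}
Let $H_x$ be the centraliser in $H$ of $x\in\cY$. By Lemma~\ref{lem:kernel}, the number in question is
\[
\sum_{\Sigma(\theta)\subseteq\cY}\langle\theta\chi,\theta\rangle=\sum_{x\in\cY}\int_{H_x}\chi(\det g)\,dg.
\]
Call $x$ \emph{special} if $\chi\circ\det$ is trivial on $H_x$. Only special $x$ contribute, and by Lemma~\ref{lem:dim3} each contributes $\ll q^{-4R-2T}$. So it suffices to show that the proportion of special elements in $\cY$ is $\ll q^{-2r}$.

We do this on each two-sided orbit, on which $\beta$ and $\gamma$ are constant modulo $\mfp$. By Lemma~\ref{lem:cyclic}, we can choose $a_1,a_2\in\Lambda$ which are dual modulo $\mfp$, under the trace form, to $\beta$ and $\tr\gamma-\gamma$. For $t\in(\mfp^\ell)^2$, let $g_t=1+t_1a_1+t_2a_2$. Left multiplication by $g_t$ permutes the orbit. It is therefore enough to prove that, for fixed $x$, the $t$ for which $g_tx$ is special are all congruent modulo $\mfp^r$.

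The matrices attached to $g_tx$ are $\beta_1(t)=g_t\beta$ and $\beta_2(t)=\gamma\adj(g_t)$. Their entries are polynomials in $t$ over $\cO$, and the linear part of $\tr\beta_i(t)$ is $t_i$ modulo $\mfp$. They commute with $g_tx$. So if $g_tx$ is special, then
\[
\chi(\det(1+b\beta_i(t)))=1\qquad\text{for all }b\in\mfp^\ell,\ i=1,2.
\]
Suppose that this holds for both $t$ and $t'$, where $t-t'$ has valuation $j<r$. For some $i$, the element $u=\tr\beta_i(t)-\tr\beta_i(t')$ has valuation $j$. For $b\in\mfp^{\ell+r-1-j}$, the quotient of the two determinants is congruent to $1+bu$ modulo $\mfp^{\ell+r}$. Thus $\chi$ is trivial on $1+\mfp^{\ell+r-1}$, a contradiction.
\end{proof}

\begin{thm}\label{thm:SL3}
For every compact discrete valuation ring $\cO$,
\[
\alpha(\SL_3(\cO))=\tilde\alpha(\GL_3(\cO))=2/3.
\]
\end{thm}

\begin{proof}
The group $\GL_3(\cO/\mfp^r)$ has order at most $q^{9r}$, and characteristic polynomials show that it has $\gg q^{3r}$ conjugacy classes. So at least half of its irreducible characters have degree $\ll q^{3r}$. They fall into $\gg q^{2r}$ classes under twisting, whence $\tilde\alpha\geq2/3$. By Lemma~\ref{lem:reduction}, it remains to prove \eqref{eq:SLsum} for $2/3<s<1$.

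Represent each twist class by a $\theta$ with $\nu_2$ minimal, and write $R=\nu_1$ and $T=\nu_2$. Suppose first that $T=0$. Then $\Gamma(\theta)$ is trivial by Corollary~\ref{cor:twist}, and $\theta(1)\gg q^{2R}$ by Proposition~\ref{prop:dim}. A matrix of type $(R,0,0)$ is determined up to $G$-conjugacy by its trace, so there are $\ll q^R$ such $\theta$. These classes contribute a convergent series.

If $T\geq1$, then $\Sigma(\theta)\subseteq\cY(R,T)$ by Corollary~\ref{cor:twist}(1). By Lemma~\ref{lem:twist}, the same is true of $\theta\chi$ for each of the $q^T$ characters $\chi$ of level at most $T$. So at least $q^T/|\Gamma(\theta)|$ members of the class are supported in $\cY$. By Lemma~\ref{lem:dim3}, the contribution of the pair $(R,T)$ to \eqref{eq:SLsum} is
\[
\ll q^{-T-(2R+T)s}\sum_{\Sigma(\theta)\subseteq\cY}|\Gamma(\theta)|^{2+s}.
\]
List the elements of $\Gamma(\theta)$ in order of increasing level $r(\chi)$. If $\chi$ is the $i$th element, then $i\ll q^{\epsilon r(\chi)}$ by Corollary~\ref{cor:twist}(2). Therefore
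\[
|\Gamma(\theta)|^{2+s}\ll\sum_{i\leq|\Gamma(\theta)|}i^{1+s}\ll\sum_{\chi\in\Gamma(\theta)}q^{\epsilon(1+s)r(\chi)}.
\]
We sum over $\theta$ using Lemma~\ref{lem:fixed}. Only characters with $\chi^3=1$ occur, and $\ll q^{\epsilon r}$ of them have level $r$. Since $\epsilon\leq2/3$ and $s<1$, we obtain
\[
\sum_{\Sigma(\theta)\subseteq\cY}|\Gamma(\theta)|^{2+s}\ll q^{R+2T}\sum_{r\geq0}q^{(\epsilon(2+s)-2)r}\ll q^{R+2T}.
\]
Finally, $\sum_{R\geq T\geq1}q^{R+T-(2R+T)s}$ converges for $s>2/3$.
\end{proof}

\section{Proof of Lemma~\ref{lem:corner}}\label{sec:proof}

Write $x=\sum_i\lambda_i\,a_i\otimes b_i$, where $(a_i)$ and $(b_i)$ are bases of $\cO^n$ and its dual, $|\lambda_1|\geq|\lambda_2|\geq\cdots$, and $\lambda_i=\varpi^{-\nu_i}$ whenever $\nu_i>0$. Let
\[
r=\nu_m,\qquad j=\#\{i\mid\nu_i>r\},\qquad k=m-j\geq1.
\]
The expression
\[
\Psi=\varpi^{\nu_1+\dots+\nu_m}\det\bigl(w_s(xv_t)\bigr)_{s,t\leq m}
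\]
is a polynomial over $\cO$ in vectors $v_t$ and covectors $w_s$. Let $V=\overline{\F}_q^{\,n}$. We will find $v_t\in V$ and $w_s\in V^*$, with $w_s(v_t)=0$ for all $s,t$, at which the reduction of $\Psi$ does not vanish.

This suffices. The $v_t$ are then the first $m$ columns of an invertible matrix whose inverse has the $w_s$ as its last $m$ rows. So the lower left $m\times m$ minor of $\adj(g)xg$, multiplied by $\varpi^{\nu_1+\dots+\nu_m}$, is a polynomial in $g$ with non-zero reduction. The lemma follows from the choice of $\ell$.

From now on we regard the $a_i$ and $b_i$ as elements of $V$ and $V^*$. Let $V_0\subseteq V$ be the annihilator of $b_1,\dots,b_j$, and let $W_0\subseteq V^*$ be the annihilator of $a_1,\dots,a_j$. On $W_0\times V_0$ we have the bilinear forms
\[
\pi(w,v)=w(v),\qquad\xi(w,v)=\sum_{\nu_i=r}w(a_i)b_i(v).
\]
The rank of $\pi$ is at least $n-2j\geq2k$.

\medskip
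\emph{i) The form $\xi-c\pi$ has rank at least $k$ for every $c\in\overline{\F}_q$.}
For $c\in\cO$, eliminating the leading $j\times j$ block of $x-\varpi^{-r}c$ shows that
\[
\rk_{r-1}(x-\varpi^{-r}c)=j+\operatorname{rank}(\xi-c\pi).
\]
As $x$ is $m$-reduced, the claim holds for $c\in\F_q$. It can fail for at most one $c\in\overline{\F}_q$, because $\pi$ has rank at least $2k$. Such a $c$ would be fixed by the Galois group, and so would lie in $\F_q$.

\medskip
\emph{ii) Reduction to dimension $2k$.}
Consider the Gram matrix of $\xi-c\pi$ with respect to $2k$ variable elements of $W_0$ and $2k$ variable elements of $V_0$. For fixed $c$, its two diagonal $k\times k$ blocks have determinants which are non-zero polynomials in disjoint sets of variables. The locus where the rank is less than $k$ therefore has codimension at least $2$. The union of these loci over all $c$ has codimension at least $1$. A generic choice thus gives subspaces $V'\subseteq V_0$ and $W'\subseteq W_0$ of dimension $2k$, on which $\pi$ is non-degenerate and every $\xi-c\pi$ has rank at least $k$.

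\medskip
\emph{iii) Choice of $k$ vectors and covectors.}
Define an endomorphism $y$ of $V'$ by $\xi(w,v)=\pi(w,yv)$ for $w\in W'$. Its eigenspaces have dimension at most $k$, so a generic $k$-dimensional subspace $A\subset V'$ contains no eigenvector. The planes $\langle v,yv\rangle$ form a family of dimension at most $2k-1$. The subspaces $A$ containing a given plane have codimension $2k$ in the Grassmannian, and there are none if $k=1$. So a generic $A$ contains no such plane either, and $y$ induces an isomorphism $A\to V'/A$.

Let $B\subset W'$ be the annihilator of $A$. Then $\xi$ is non-degenerate on $B\times A$. Since $\pi$ is non-degenerate on $W'\times V'$, we also have $A\cap W_0^\perp=0$ and $B\cap V_0^\perp=0$.

\medskip
\emph{Conclusion.}
Let $V_1$ be a generic $m$-dimensional subspace with $A\subseteq V_1\subseteq B^\perp$. We have $V_1+V_0=V$, because $B^\perp+V_0=V$ and $\dim V_1/A=j$. We also have $V_1\cap W_0^\perp=0$, because $A\cap W_0^\perp=0$, $\dim W_0^\perp=j$ and $\dim B^\perp/A=n-2k\geq2j$. Equivalently, $V_1^\perp+W_0=V^*$.

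Choose $v_1,\dots,v_j\in V_1$ independent modulo $V_0$, and $w_1,\dots,w_j\in V_1^\perp$ independent modulo $W_0$. Let $v_{j+1},\dots,v_m$ and $w_{j+1},\dots,w_m$ be bases of $A$ and $B$. Then $w_s(v_t)=0$ for all $s,t$. By the Cauchy--Binet formula, the reduction of $\Psi$ takes the value
\[
\det\bigl(w_s(a_i)\bigr)_{s,i\leq j}\cdot\det\bigl(b_i(v_t)\bigr)_{i,t\leq j}\cdot\det\bigl(\xi(w_s,v_t)\bigr)_{s,t>j},
\]
and all three factors are non-zero. \qed

\end{document}
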